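# Fomenko–Mishchenko Theory, Highest Weight Modules, and Characteristic Cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a complex simple Lie algebra and $y$ a regular element of a Cartan subalgebra. The Fomenko–Mishchenko algebra $\mathcal H_y$, whose level sets polarize dense open parts of the regular adjoint orbits, lifts to a commutative subalgebra $\mathcal A_y$ of $U(\mathfrak g)$. The characters of $\mathcal A_y$ are opers for the Langlands dual group $\check G$. Feigin, Frenkel and Rybnikov found the joint spectrum of $\mathcal A_y$ on finite-dimensional modules. We find it, with multiplicities, on every module in category $\mathcal O$.

Every joint eigenspace in a Verma module is a line. A character occurs in $\mathcal O$ exactly when its monodromy is triangular. For a regular integral infinitesimal character, monodromy defines a holomorphic map from opers to the cotangent bundle of the flag variety of $\check G$. The main result says that the spectrum of $\mathcal A_y$ on a simple module $L_w$ is the pullback, under this map, of the characteristic cycle of the intersection complex of the Schubert variety indexed by $w$.

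The formula extends to Gaudin models with any number of factors. It follows that every microlocal multiplicity of a Schubert variety is the multiplicity of an explicit eigenvalue. It also follows that the Kazhdan–Lusztig character formula keeps nonnegative coefficients when the Kazhdan–Lusztig numbers are replaced by local Euler obstructions.

**Keywords:** shift of argument, quantization, Hessenberg varieties, opers, Gaudin model, category $\mathcal O$, characteristic cycles

**MSC classification codes:** 17B10, 17B63, 17B80, 14M15, 32S60, 34M40

## 0. Introduction

**0.1.** Let $\mathfrak g=\mathfrak n_-+\mathfrak h+\mathfrak n$ be a complex simple Lie algebra of rank $\ell$, with Weyl group $W$, simple roots $\alpha_i$ and half-sum of positive roots $\rho$. Put $n=\dim\mathfrak n$ and $b=n+\ell$. The Killing form identifies $\mathfrak g$ with $\mathfrak g^*$ and $\mathfrak h$ with $\mathfrak h^*$. Let $I_1,\dots,I_\ell$ be homogeneous generators of $S(\mathfrak g)^{\mathfrak g}$, of degrees $d_j$.

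Fix a regular element $y\in\mathfrak h$. The coefficients of the polynomials $s\mapsto I_j(x+sy)$ generate a Poisson commutative subalgebra $\mathcal H_y\subset S(\mathfrak g)$ [MF]. Let $e$ be the sum of the simple root vectors and put $\mathrm{Hess}=e+\mathfrak b_-$. By Tarasov [T] and Kostant [K3, Theorem 3.6], restriction is an isomorphism
$$\mathcal H_y\xrightarrow{\ \sim\ }\mathbb C[\mathrm{Hess}].\tag{0.1}$$
Kostant deduces that the level sets of $\mathcal H_y$ polarize a dense open part of each regular adjoint orbit, transversally to $\mathrm{Hess}$.

A polarization is the starting point of quantization. In this case there is a commutative subalgebra $\mathcal A_y\subset U(\mathfrak g)$ with $\operatorname{gr}\mathcal A_y=\mathcal H_y$, by [R] and [FFT]. It contains $\mathfrak h$ and the center of $U(\mathfrak g)$, and its characters take the place of the level sets. The quantum problem is to find which characters $\chi$ occur in a given module $M$, and how often. We write $\operatorname{mult}(\chi,M)$ for the dimension of the generalized eigenspace.

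**0.2.** Let $\check G\supset\check B\supset\check T$ be the adjoint group Langlands dual to $\mathfrak g$, with a Borel subgroup and a maximal torus. By [FFT] the characters of $\mathcal A_y$ form an affine space $\mathrm{Op}$ of $\check G$-connections on $\mathbb C^\times$, called opers. They have a regular singularity at $0$ and an irregular one at $\infty$. Definitions are recalled in §2.

**Theorem 0.1** (Feigin–Frenkel–Rybnikov). *As an $\mathcal A_y$-module, a finite-dimensional simple module is the coordinate ring of the scheme of opers with trivial monodromy and the corresponding exponent at $0$.*

Less is known for infinite-dimensional highest weight modules. The Bethe ansatz produces eigenvectors in Verma modules [FFT]. The paper [EFK] studies Gaudin models on contragredient Verma modules, in detail for $\mathfrak{sl}_2$, and relates their spectra to opers with solvable monodromy. We know of no earlier determination of the spectrum on general simple highest weight modules in higher rank.

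**0.3.** Our first result comes directly from (0.1). Let $M(\nu)$ be the Verma module of highest weight $\nu$.

**Theorem 0.2.** *For every $\nu\in\mathfrak h^*$, each nonzero joint eigenspace of $\mathcal A_y$ in $M(\nu)$ is one-dimensional.*

An oper has a distinguished fundamental solution in a sector at $\infty$. Its monodromy is therefore an element $g(\chi)\in\check G$, and not only a conjugacy class.

**Theorem 0.3.** *A character $\chi$ occurs in some module of category $\mathcal O$ if and only if $g(\chi)\in\check B$.*

Now let $\Lambda$ be a regular antidominant integral weight. For $w\in W$ put $M_w=M(w\Lambda-\rho)$, and let $L_w$ be its simple quotient. The opers with this infinitesimal character form an affine space $\mathrm{Op}_\Lambda$ of dimension $n$. Their monodromy is unipotent, and the solutions at $0$ single out a Borel subgroup containing it. With $\mathcal B=\check G/\check B$, this gives a holomorphic map
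$$\phi:\mathrm{Op}_\Lambda\longrightarrow T^*\mathcal B .\tag{0.2}$$

Let $\mathcal B_v$ be the Schubert cell of $v\in W$, of dimension $|v|$, and let $T_v$ be the closure of its conormal bundle. The intersection complex of $\overline{\mathcal B}_w$ has a characteristic cycle
$$CC(IC_w)=\sum_{v\le w}m_{v,w}[T_v].\tag{0.3}$$
The integers $m_{v,w}\ge0$ are the microlocal multiplicities. One has $m_{w,w}=1$. They need not vanish for $v\ne w$, even in type $A$ [KS]. The sets $\phi^{-1}(T_v)$ will turn out to be discrete. Let $i(\chi,T_v)$ be the local intersection multiplicity of $\phi$ with $T_v$ at $\chi$. Our main result is the following.

**Theorem 0.4.** *For all $\chi\in\mathrm{Op}_\Lambda$ and $w\in W$,*
$$\operatorname{mult}(\chi,L_w)=\sum_v m_{v,w}\,i(\chi,T_v).\tag{0.4}$$
*In particular, $\chi$ occurs in $L_w$ if and only if $\phi(\chi)$ lies in the characteristic variety of $IC_w$.*

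For the longest element $w_0$ the module is finite-dimensional and the cycle is the zero section. This case is Theorem 0.1, which is an input to the proof. Theorem 4.3 below gives the corresponding formula for Verma modules of arbitrary highest weight, singular and nonintegral ones included. By additivity it determines the spectrum on all of $\mathcal O$.

Let $\mathrm{Eu}_v(u)$ be the local Euler obstruction of $\overline{\mathcal B}_v$ along $\mathcal B_u$. Let $\chi_v$ be the character of $\mathcal A_y$ on the highest weight line of $L_v$.

**Corollary 0.5.** *(a) The formal character*
$$\Theta_v=\sum_{u\le v}(-1)^{|v|-|u|}\,\mathrm{Eu}_v(u)\operatorname{ch}M_u$$
*has nonnegative coefficients, and $\operatorname{ch}L_w=\sum_v m_{v,w}\Theta_v$.*

*(b) One has $m_{v,w}\le\operatorname{mult}(\chi_v,L_w)\le\dim (L_w)_{v\Lambda-\rho}$.*

Suppose $m_{v,w}>0$ with $v\neq w$. Then $L_v$ and $L_w$ share an eigenvalue for every regular $y$. Both are composition factors of $M_w$, so by Theorem 0.2 the algebra $\mathcal A_y$ is never diagonalizable on $M_w$.

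**0.4.** The algebra $\mathcal A_y$ is the one-point case of the Gaudin algebra $\mathcal A\subset U(\mathfrak g)^{\otimes r}$ attached to $y$ and to distinct points $z_1,\dots,z_r\in\mathbb C$. We prove Theorems 0.3 and 0.4 for all $r$. With a few auxiliary points, the first inequality in Corollary 0.5(b) becomes an equality.

**Theorem 0.6.** *Fix $v\in W$, and an integer $K$ with $K>|\langle\Lambda,\alpha^\vee\rangle|$ for all roots $\alpha$. Let $p_1,\dots,p_\ell$ be general polynomials of degree $K$. Place the $i$-th fundamental module at each zero of $p_i$, and let $V$ be the tensor product of these modules. Place one more module at $z=0$. Let $\chi$ be the character of $\mathcal A$ on the highest weight line of $L_v\otimes V$. Then*
$$m_{v,w}=\operatorname{mult}(\chi,L_w\otimes V)\qquad\text{for all }w\in W.\tag{0.5}$$

Thus the characteristic cycles of Schubert varieties of $\check G$ are computed by linear algebra in weight spaces of $\mathfrak g$-modules.

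The role of the Steinberg variety in the theory of opers comes from Frenkel and Gaitsgory [FG]. Passing from a family of Verma modules to characteristic cycles, by specializing components of that variety, is the mechanism used by Breuil, Hellmann and Schraen [BHS] for Galois representations. We borrow it from there.

Two things are not proved here. Our formulas give the dimensions of generalized eigenspaces, not their module structure. We also do not know whether $V$ can be omitted from (0.5) for suitable $\Lambda$ and $y$.

## 1. The Hessenberg variety and Verma modules

**1.1.** Let $\psi$ be the character $x\mapsto(e,x)$ of $\mathfrak n_-$. Let $J$ be the right ideal of $U(\mathfrak g)$ generated by the elements $x-\psi(x)$ with $x\in\mathfrak n_-$. The following is a formal consequence of (0.1).

**Proposition 1.1.** *One has $U(\mathfrak g)=J\oplus\mathcal A_y$.*

**Proof.** Give degree $k+1$ to root vectors of height $k$, and degree $1$ to $\mathfrak h$. This defines the Kazhdan filtration of $U(\mathfrak g)$. The induced filtration of $U(\mathfrak g)/J\cong U(\mathfrak b)$ starts in degree $0$. Its associated graded is $S(\mathfrak g)/(x-\psi(x))=\mathbb C[\mathrm{Hess}]$; see [K2].

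The algebra $\mathcal A_y$ is commutative and contains $\mathfrak h$, so its elements have weight zero. On elements of weight zero the Kazhdan filtration is the usual one. The associated graded of the map $\mathcal A_y\to U(\mathfrak g)/J$ is therefore (0.1). Hence this map is bijective. QED

**1.2.** The functor $M\mapsto M/JM$ is exact on $\mathcal O$; see [K2, §4] and [Ba]. It takes a Verma module to a line, since a Verma module is free of rank one over $U(\mathfrak n_-)$. Let $\mathrm{wh}:M(\nu)\to\mathbb C$ be the resulting functional.

**Proof of Theorem 0.2.** A nonzero submodule of $M(\nu)$ contains a singular vector, and hence a Verma submodule. By exactness, $\mathrm{wh}$ is nonzero on that Verma submodule.

Let $m$ be a joint eigenvector with $\mathrm{wh}(m)=0$. Proposition 1.1 gives $U(\mathfrak g)m=Jm+\mathbb Cm$. So $\mathrm{wh}$ vanishes on the submodule generated by $m$, and $m=0$. Thus $\mathrm{wh}$ is injective on each joint eigenspace. QED

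## 2. Opers and the Gaudin algebra

**2.1.** The Cartan subalgebra of $\check{\mathfrak g}$ is $\mathfrak h^*$, and its roots are the coroots $\alpha^\vee$. Let $\check N$ and $\check N_-$ be the standard maximal unipotent subgroups. Let $\check e=\sum_i\check e_i$ be the sum of the simple root vectors, and complete $\check e$ and $2\rho$ to a principal $\mathfrak{sl}_2$-triple. Choose a basis $f_1,\dots,f_\ell$ of the centralizer of its third member, with $[\rho,f_j]=(1-d_j)f_j$.

By [K1], each element of $\check e+\check{\mathfrak b}_-$ is conjugate, under a unique element of $\check N_-$, to one of the form $\check e+\sum c_jf_j$. Regard the $I_j$ as $W$-invariants on $\mathfrak h^*$, hence as invariants on $\check{\mathfrak g}$. We choose them so that $I_j(\check e+\sum c_kf_k)=c_j$.

Similarly [DS], an operator $\partial+\check e+a(z)$, with $a$ valued in $\check{\mathfrak b}_-$, is carried by a unique $\check N_-$-valued gauge transformation to the form
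$$\partial+\check e+\sum_j v_j(z)f_j .\tag{2.1}$$
The $v_j$ and the gauge transformation are differential polynomials in $a$. When $a=\xi$ is valued in $\mathfrak h^*$, one calls (2.1) the *Miura transform* of $\xi$. In that case
$$v_j=I_j(\xi)+(\text{monomials containing a derivative of }\xi),\tag{2.2}$$
and $v_j$ is homogeneous of weight $d_j$ when $\xi^{(k)}$ is given weight $k+1$.

**2.2.** Fix distinct points $z_1,\dots,z_r$ and put $p=\prod_a(z-z_a)$. Let $\mathrm{Op}$ be the space of operators (2.1) such that $p^{d_j}v_j$ is a polynomial and $v_j(\infty)=I_j(y)$ for all $j$. It is an affine space of dimension $r\sum d_j=rb$.

Since $y$ is regular, the differentials $dI_j(y)$ are linearly independent [K1]. Solving (2.2) recursively, one sees that each $\chi\in\mathrm{Op}$ is the Miura transform of a unique formal series
$$\xi_\chi=y+\mu(\chi)z^{-1}+\cdots\ \in\ \mathfrak h^*[[z^{-1}]].\tag{2.3}$$

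Put $t=z-z_a$. After the gauge transformation $t^{-\rho}$ and multiplication by $t$, the operator $\chi$ becomes
$$t\partial+\check e+\rho+\sum_j t^{d_j}v_jf_j .\tag{2.4}$$
Its coefficients are holomorphic at $t=0$. The class of their value there in $\mathfrak h^*/W$ is the *exponent* $c_a(\chi)$. If $\chi$ is the Miura transform of a function having at most a simple pole at $z_a$, with residue $\nu$, then $c_a(\chi)$ is the class of $\nu+\rho$.

The map $c=(c_a):\mathrm{Op}\to(\mathfrak h^*/W)^r$ is smooth, and its fibers are affine spaces of dimension $rn$. Put $\mathfrak a=(\mathfrak h^*)^r$. For $\Lambda\in\mathfrak a$ let $\mathrm{Op}_\Lambda$ be the fiber of $c$ over the class of $\Lambda$. For $\nu\in\mathfrak a$ write $|\nu|=\sum_a\nu_a$ and $\nu+\rho=(\nu_a+\rho)_a$.

**2.3.** We use the following results of [FFT, §5] and [FFR], in the multi-point form given there. Our conventions differ from theirs by a Chevalley involution and by signs.

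**Theorem 2.1** (Feigin–Frenkel–Toledano Laredo, Feigin–Frenkel–Rybnikov). *There is an isomorphism of $\mathbb C[\mathrm{Op}]$ onto a commutative subalgebra $\mathcal A\subset U(\mathfrak g)^{\otimes r}$. It equals $\mathcal A_y$ when $r=1$ and $z_1=0$, and it has the following properties.*

*(a) The function $\langle\mu(\chi),h\rangle$ corresponds to $h\in\mathfrak h$, embedded diagonally.*

*(b) Let $\nu_1,\dots,\nu_r$ be dominant integral. Then $V(\nu_1)\otimes\dots\otimes V(\nu_r)$ is isomorphic, as an $\mathcal A$-module, to the coordinate ring of the finite subscheme of $\mathrm{Op}_{\nu+\rho}$ on which the monodromy at every $z_a$ is trivial.*

Part (a) is seen by comparing coefficients of $z^{-1}$. The image of $v_j(z)$ is a Segal–Sugawara field with expansion $I_j(y)+z^{-1}dI_j(y)+O(z^{-2})$, where $dI_j(y)\in\mathfrak h$ is embedded diagonally.

The subscheme in (b) is defined by the coefficients of the nilpotent residue [FG, §2.9]. The local monodromy is conjugate to the exponential of $-2\pi i$ times that residue. So the same subscheme is defined by setting the monodromy equal to $1$.

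By (a), the generalized $\chi$-eigenspace in a tensor product of modules from $\mathcal O$ lies in the weight space $\mu(\chi)$. Thus $\operatorname{mult}(\chi,\cdot)$ is finite, and it is additive on exact sequences in each factor.

## 3. Opers with triangular monodromy

**3.1.** We recall the Stokes theory at $\infty$; see [Bo, §2]. The value of $\check e+\sum v_jf_j$ at $\infty$ does not depend on $\chi$. It is conjugated to $\check e+y$ by some $n_-\in\check N_-$, and then to $y$ by some $n_+\in\check N$. There is a unique $\hat\gamma\in\check G[[z^{-1}]]$, with constant term $n_+n_-$, that carries $\chi$ to an operator $\partial+y+\mu'/z$ with $\mu'\in\mathfrak h^*$.

Fix a general direction. It determines two sectors that cover a punctured neighborhood of $\infty$. On them $\hat\gamma$ has Borel sums $\gamma_1,\gamma_2$, which depend holomorphically on $\chi$. We obtain fundamental solutions
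$$\Psi_k=\gamma_k^{-1}e^{-yz}z^{-\mu'},\qquad k=1,2.$$
Up to a factor from $\check T$, they differ on the two overlaps by Stokes multipliers $S\in U$ and $S'\in U'$. Here $U$ and $U'$ are opposite maximal unipotent subgroups normalized by $\check T$. With suitable labelling, the monodromy of $\Psi=\Psi_1$ along a large circle is $S's\,S$ with $s\in\check T$.

Choose positively oriented loops around the points $z_a$, based in the first sector, whose product is the large circle. Let $g_a(\chi)\in\check G$ be the monodromy of $\Psi$ along the $a$-th loop. These are holomorphic functions on $\mathrm{Op}$. Define an analytic subspace
$$E=\{\chi\in\mathrm{Op}\mid g_a(\chi)\in\check B\text{ for all }a\}.\tag{3.1}$$
It is locally cut out by $rn$ equations, so its components have dimension at least $r\ell$. For $\chi\in E$ let $\tau_a(\chi)$ be the image of $g_a(\chi)$ in $\check T$.

**Lemma 3.1.** *One has $\chi\in E$ if and only if $\xi_\chi$ is a rational function. In that case*
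$$\xi_\chi=y+\sum_a\frac{\nu_a}{z-z_a}-\sum_i\alpha_i\frac{q_i'}{q_i},\tag{3.2}$$
*where the $q_i$ are monic polynomials not vanishing at any $z_a$. In the gauge $\partial+\check e+\xi_\chi$ the solution $\Psi$ takes values in $\check B$, and $\tau_a(\chi)=\exp(-2\pi i\nu_a)$.*

**Proof.** Let $\chi\in E$. Then $F=\Psi\check B$ is a single-valued horizontal map from $\mathbb C\setminus\{z_a\}$ to $\mathcal B$. At each $z_a$ the singularity is regular. The Plücker coordinates of $\Psi$ are therefore a power of $z-z_a$ times meromorphic functions, and $F$ extends across $z_a$.

We also have $S's\,S\in\check B$. Now $\check B=(\check B\cap U')\check T(\check B\cap U)$, and factorization in $U'\check TU$ is unique. Hence $S,S'\in\check B$. It follows that $F=\gamma_k^{-1}\check B$ on both sectors. So $F$ extends to $\infty$, with value $n_-^{-1}\check B$, and $F$ is rational.

Write $F=n(z)^{-1}\check B$, where $n(z)\in\check N_-$ is rational and $n(\infty)=n_-$. Because $F$ is horizontal, $n(z)$ carries $\chi$ to an operator $\partial+\check e+\xi$, with $\xi$ valued in $\mathfrak h^*$, rational, and equal to $y$ at $\infty$. Thus $\xi=\xi_\chi$, and $n\Psi$ takes values in $\check B$.

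Let $\omega_i^\vee$ be the $i$-th fundamental coweight of $\mathfrak g$, that is, a fundamental weight of $\check{\mathfrak g}$. In the corresponding representation, the highest diagonal matrix coefficient of $\Psi$ is unchanged by $n(z)$. It is therefore a nonzero multiple of $\exp(-\int\langle\xi,\omega_i^\vee\rangle)$. This coefficient is locally holomorphic away from the $z_a$ and has moderate growth at the $z_a$. Taking logarithmic derivatives gives (3.2). The formula for $\tau_a$ follows by projecting $n\Psi$ to $\check T$.

Conversely, suppose $\xi_\chi$ is rational. Then a rational $n(z)$ as above carries $\chi$ to $\partial+\check e+\xi_\chi$. This operator can be formally diagonalized inside $\check B$, so $\hat\gamma^{-1}\check B=n(z)^{-1}\check B$. Borel summation is an algebra homomorphism that fixes convergent series. Hence $\Psi\check B=\gamma_1^{-1}\check B=n(z)^{-1}\check B$ is single-valued, and $\chi\in E$. QED

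**3.2.** Let $Q_+$ be the monoid generated by the simple roots, and let $\beta=\sum\beta_i\alpha_i\in Q_+$. Consider pairs $(\nu,q)$, where $\nu\in\mathfrak a$ and $q=(q_i)$ consists of monic polynomials of degrees $\beta_i$. We now allow the $q_i$ to vanish at the $z_a$. Let $\mathcal M_\beta$ be the set of pairs for which the Miura transform of the right side of (3.2) lies in $\mathrm{Op}$.

By the homogeneity in §2.1, this condition says that certain polynomials are divisible by powers of $\prod q_i$. So $\mathcal M_\beta$ is an affine variety, and the Miura transform is a morphism $\mathcal M_\beta\to\mathrm{Op}$.

**Lemma 3.2.** *The projection $\mathcal M_\beta\to\mathfrak a$ is finite.*

**Proof.** It suffices to show that the zeros of the $q_i$ stay bounded when $\nu$ does. Suppose not. Take a sequence along which $\nu$ converges and the largest modulus $R$ of a zero tends to infinity. Passing to a subsequence, we may assume that the zeros divided by $R$ converge to points $\zeta_k$. Let $i_k$ be the index of the polynomial to which the $k$-th zero belongs.

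Locally uniformly away from $0$ and the $\zeta_k$, we have
$$R\,\bigl(\xi(R\zeta)-y\bigr)\longrightarrow\eta(\zeta)=\frac{|\nu|}{\zeta}-\sum_k\frac{\alpha_{i_k}}{\zeta-\zeta_k}.$$
The derivatives of $\xi$, evaluated at $R\zeta$, are $O(R^{-2})$. By (2.2),
$$R\,\bigl(v_j(R\zeta)-I_j(y)\bigr)\longrightarrow\langle dI_j(y),\eta(\zeta)\rangle .$$

The left side has poles only at the points $z_a/R$, which tend to $0$. By Cauchy's formula the limit has no pole at a nonzero point. Since the $dI_j(y)$ form a basis, the same holds for $\eta$. But some $\zeta_k$ has modulus $1$, and the residue of $\eta$ there is minus a nonempty sum of simple roots. This is a contradiction. QED

**Proposition 3.3.** *Every irreducible component $E'$ of $E$ is an algebraic variety of dimension $r\ell$. It determines an element $\beta\in Q_+$, called its level, and a closed irreducible subvariety $\widetilde E'\subset\mathrm{Op}\times\mathfrak a$. The variety $\widetilde E'$ maps birationally onto $E'$ and finitely onto $\mathfrak a$. For $(\chi,\nu)\in\widetilde E'$ one has*
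$$c_a(\chi)=W(\nu_a+\rho),\qquad\mu(\chi)=|\nu|-\beta,\qquad\tau_a(\chi)=\exp(-2\pi i\nu_a).\tag{3.3}$$
*There are finitely many components of each level.*

**Proof.** Let $C$ run over those irreducible components of the varieties $\mathcal M_\beta$ on which no $q_i(z_a)$ vanishes identically. The first equation of (3.3) holds on $C$. Together with Lemma 3.2, it shows that $C\to\mathrm{Op}$ is finite. So the image of $C$ is a closed irreducible variety of dimension at most $r\ell$.

By Lemma 3.1 these countably many images cover $E$. By Baire's theorem $E'$ lies in one of them. Since $\dim E'\ge r\ell$, and an irreducible algebraic variety is analytically irreducible, $E'$ equals that image. Thus $\dim C=r\ell$, and $C\to\mathfrak a$ is finite and surjective.

For general $\chi\in E'$, the function $\xi_\chi$ determines $\nu$, $q$ and $\beta$ through (3.2). So $C$ is unique and $C\to E'$ is birational. Let $\widetilde E'$ be the image of $C$ in $\mathrm{Op}\times\mathfrak a$. The equations (3.3) hold at general points by Lemma 3.1, and hence everywhere. QED

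The components of an analytic space form a locally finite family. So Proposition 3.3 shows that $E\cap\mathrm{Op}_\Lambda$ is discrete for every $\Lambda$.

Let $m(E')$ be the multiplicity of the analytic space $E$ along $E'$. Define an algebraic cycle on $\mathrm{Op}\times\mathfrak a$ by
$$Z_\beta=\sum_{E'\text{ of level }\beta}m(E')\,[\widetilde E'].\tag{3.4}$$
For $\nu\in\mathfrak a$, let $Z_\beta|_\nu$ be its intersection with $\mathrm{Op}\times\{\nu\}$. This is an effective zero-cycle on $\mathrm{Op}$.

## 4. The Steinberg variety and the spectrum of Verma modules

**4.1.** Let $\widetilde G=\{(g,F)\in\check G\times\mathcal B\mid gF=F\}$. There is a smooth map $\kappa:\widetilde G\to\check T$, sending $(g,h\check B)$ to the image of $h^{-1}gh$ in $\check T$. Put
$$\mathrm{St}=\{(g,F)\in\widetilde G\mid g\in\check B\}.$$
The part of $\mathrm{St}$ over a Schubert cell $\mathcal B_x$ is smooth and irreducible of dimension $b$, and $\kappa$ has $n$-dimensional fibers on it. Let $\mathrm{St}_x$ be its closure. On $\mathrm{St}_x$ the image of $g$ in $\check T$ equals $x(\kappa(g,F))$.

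For $s\in\check T$, the varieties $\mathrm{St}_x$ and $\kappa^{-1}(s)$ meet properly. Let $C_x(s)$ be their intersection cycle, an effective cycle of dimension $n$.

The logarithm identifies $\kappa^{-1}(1)$ with $T^*\mathcal B$, and $\mathrm{St}\cap\kappa^{-1}(1)$ with $\bigcup T_v$. The cycle $C_x(1)$ contains $T_x$ with multiplicity one. The variety $T_{w_0}$ is the zero section, and it is defined by $g=1$.

For tuples $x\in W^r$ and $s\in\check T^r$, the symbols $\mathrm{St}_x$, $C_x(s)$ and $T_x$ denote the products over the $r$ factors.

**4.2.** Call $\Lambda\in\mathfrak a$ *antidominant* if no $\langle\Lambda_a,\alpha^\vee\rangle$ with $\alpha>0$ is a positive integer. Every $W^r$-orbit contains such an element. Fix one, let $D$ be a small ball around it, and put
$$Y=\{(\chi,\Lambda')\in\mathrm{Op}\times D\mid\chi\in\mathrm{Op}_{\Lambda'}\}.$$
This is a complex manifold of dimension $rb$, smooth over $D$.

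For $(\chi,\Lambda')\in Y$, a unique constant element of $\check N_-$ carries (2.4) to the form
$$t\partial+\check e+\Lambda'_a+O(t).$$
On $\check{\mathfrak g}/\check{\mathfrak b}$, the operator $k+\operatorname{ad}(\check e+\Lambda_a')$ has eigenvalues $k-\langle\Lambda_a',\alpha^\vee\rangle$ with $\alpha>0$. These are nonzero for all integers $k\geq1$.

By the Briot–Bouquet theorem, there is a unique horizontal holomorphic germ with values in $\mathcal B$ that equals $\check B$ at $t=0$. It depends holomorphically on $(\chi,\Lambda')$. Continue it back along the $a$-th loop and write it as $\Psi F_a$, with $F_a\in\mathcal B$. Then $g_aF_a=F_a$. We obtain a holomorphic map
$$\Phi=\bigl((g_a,F_a)\bigr)_a:Y\longrightarrow\widetilde G^{\,r},\qquad\kappa\circ\Phi(\chi,\Lambda')=\exp(-2\pi i\Lambda').\tag{4.1}$$

Put $s=\exp(-2\pi i\Lambda)$, and let $\phi:\mathrm{Op}_\Lambda\to\kappa^{-1}(s)$ be the restriction of $\Phi$. For $r=1$ and $\Lambda$ regular integral, this is the map (0.2).

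The source of $\phi$ has dimension $rn$, and the target has dimension $2rn$. The set $\phi^{-1}(\mathrm{St}^r)=E\cap\mathrm{Op}_\Lambda$ is discrete. So an $rn$-dimensional cycle $C$ on $\mathrm{St}^r\cap\kappa^{-1}(s)$ has a pullback
$$\phi^*C=\sum_\chi i(\chi,C)\,[\chi].$$
If $C$ is effective, then $i(\chi,C)>0$ exactly when $\phi(\chi)$ lies on $C$. All the intersections used below are proper. Their multiplicities can therefore be computed by Serre's formula in analytic local rings, and they obey the usual associativity rules.

**Proposition 4.1.** *Let $x\in W^r$ and $\nu=x\Lambda-\rho$. Then*
$$\phi^*C_x(s)=\sum_{\beta\in Q_+}Z_\beta|_\nu .\tag{4.2}$$

**Proof.** The map $\Phi^{-1}(\mathrm{St}_x)\to D$ has discrete fibers, and $\mathrm{St}_x$ has codimension $rn$. So $\Phi^{-1}(\mathrm{St}_x)$ has pure dimension $r\ell$, and each of its components has open image in $D$. In particular the cycle $\Phi^*[\mathrm{St}_x]$ is defined. By (4.1) and associativity, its intersection with the fiber $\Lambda'=\Lambda$ is $\phi^*C_x(s)$.

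Embed $Y$ in $\mathrm{Op}\times\mathfrak a$ by $(\chi,\Lambda')\mapsto(\chi,x\Lambda'-\rho)$. By (3.3), the part of $Z_\beta$ over $xD-\rho$ lies in the image, and the sum $\sum_\beta Z_\beta$ is locally finite. It suffices to show that this sum equals $\Phi^*[\mathrm{St}_x]$ over $xD-\rho$.

We may check this over the dense open set $D^\circ\subset D$ on which each $\exp(-2\pi i\Lambda_a')$ is regular and has trivial stabilizer in $W$. Over $D^\circ$ the map $Y\to\mathrm{Op}$ is étale. The map $\widetilde G\to\check G$ is étale at the points concerned. There $\mathrm{St}_{x_a}$ is the smooth, open and closed part of the preimage of $\check B$ on which the image of $g$ in $\check T$ is $x_a(\kappa)$.

Hence, over $D^\circ$, the cycle $\Phi^*[\mathrm{St}_x]$ is the part of the étale pullback of $[E]$ on which
$$\tau_a(\chi)=\exp(-2\pi i\,x_a\Lambda_a')\quad\text{for all }a.$$
Let $(\chi,\nu')\in\widetilde E'$ with $\chi\in\mathrm{Op}_{\Lambda'}$ and $\Lambda'\in D^\circ$. By (3.3) we have $\nu'+\rho=x'\Lambda'$ for some $x'\in W^r$. Since $\rho$ is a cocharacter of $\check T$, it follows that $\tau_a(\chi)=\exp(-2\pi i\,x_a'\Lambda_a')$. So the displayed condition says exactly that $x'=x$. This identifies the two cycles. QED

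**4.3.** For $\nu\in\mathfrak a$ write $M(\nu)=\bigotimes_aM(\nu_a)$. Its weight space of weight $|\nu|-\beta$ is identified with a fixed subspace of $U(\mathfrak n_-)^{\otimes r}$. The algebra $\mathcal A$ acts on that subspace by matrices that are polynomial in $\nu$.

We obtain a module over $\mathbb C[\mathrm{Op}\times\mathfrak a]$ that is free of finite rank over $\mathbb C[\mathfrak a]$. Let $S_\beta$ be its support cycle. Every component of $S_\beta$ is finite and surjective over $\mathfrak a$. By freeness,
$$S_\beta|_\nu=\sum_{\mu(\chi)=|\nu|-\beta}\operatorname{mult}(\chi,M(\nu))\,[\chi].\tag{4.3}$$

**Theorem 4.2.** *One has $S_\beta=Z_\beta$ for all $\beta\in Q_+$.*

**Proof.** Let $\nu$ be integral, with $\langle\nu_a,\alpha_i^\vee\rangle\ge\operatorname{ht}\beta$ for all $a$ and $i$. We first show that $S_\beta|_\nu=Z_\beta|_\nu$.

Put $\Lambda=w_0(\nu+\rho)$, where $w_0$ acts in each factor. By (4.2) and (3.3), $Z_\beta|_\nu$ is the part of $\phi^*C_{w_0}(1)$ on which $\mu=|\nu|-\beta$. Let $\chi$ be a point of this part, and suppose that $\phi(\chi)\in T_u$ for some $u\in W^r$.

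Apply (4.2) with $x=u$ and $\nu'=u\Lambda-\rho$. It gives $\mu(\chi)=|\nu'|-\beta'$ for some $\beta'\in Q_+$. Hence
$$\beta=\beta'+\sum_a(\nu_a-\nu_a').$$
Each $\nu_a-\nu_a'$ lies in $Q_+$. If $u_a\ne w_0$, its height is at least $\min_i\langle\nu_a+\rho,\alpha_i^\vee\rangle$, which exceeds $\operatorname{ht}\beta$. So $u_a=w_0$ for all $a$.

Therefore only the zero section contributes to $Z_\beta|_\nu$, and it does so with multiplicity one. Its preimage in $\mathrm{Op}_\Lambda$ is the scheme of Theorem 2.1(b). This scheme is cut out locally by $rn$ equations in a manifold of dimension $rn$. So the intersection multiplicity at a point is the length of the local ring.

Theorem 2.1 now shows that $Z_\beta|_\nu$ is the spectrum, with multiplicities, of the weight space $|\nu|-\beta$ in $\bigotimes V(\nu_a)$. By the choice of $\nu$, the surjection $M(\nu)\to\bigotimes V(\nu_a)$ is bijective in that weight. This proves that $S_\beta|_\nu=Z_\beta|_\nu$.

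Such $\nu$ are Zariski dense in $\mathfrak a$. The finitely many varieties occurring in $S_\beta$ or $Z_\beta$ are irreducible, finite and surjective over $\mathfrak a$. Two distinct ones meet only over a proper closed subset of $\mathfrak a$. Choose $\nu$ as above outside all these subsets. The fibers of the distinct varieties are then nonzero cycles with disjoint supports. Equality of the fibers forces equality of the coefficients. QED

**Theorem 4.3.** *Let $\Lambda\in\mathfrak a$ be antidominant, let $x\in W^r$, and put $s=\exp(-2\pi i\Lambda)$. Every character of $\mathcal A$ occurring in $M(x\Lambda-\rho)$ lies in $\mathrm{Op}_\Lambda$, and for $\chi\in\mathrm{Op}_\Lambda$ one has*
$$\operatorname{mult}\bigl(\chi,M(x\Lambda-\rho)\bigr)=i\bigl(\chi,C_x(s)\bigr).\tag{4.4}$$
*A character $\chi\in\mathrm{Op}$ occurs in some tensor product of modules from $\mathcal O$ if and only if $\chi\in E$. Equivalently, $\xi_\chi$ is rational.*

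**Proof.** The first two assertions follow from (3.3), (4.2), (4.3) and Theorem 4.2.

By additivity, a character occurs in some tensor product of modules from $\mathcal O$ exactly when it occurs in some $M(\nu)$. Such characters form the projection to $\mathrm{Op}$ of the union of the supports of the $S_\beta$. By Theorem 4.2 and Proposition 3.3, this projection is $E$. The last equivalence is Lemma 3.1. QED

For $r=1$, the last part of Theorem 4.3 is Theorem 0.3.

Note also the case $\beta=0$. The variety $\mathcal M_0$ is the graph of the Miura transform. So the character of $\mathcal A$ on the highest weight line of $M(\nu)$ is the Miura transform of
$$y+\sum_a\frac{\nu_a}{z-z_a}.\tag{4.5}$$

## 5. Simple modules and characteristic cycles

**5.1.** From now on each $\Lambda_a$ is regular, antidominant and integral, so that $s=1$. For $x\in W$ let $j_x:\mathcal B_x\to\mathcal B$ be the inclusion. We use the following result of Ginzburg [G]; see [BHS, §2.4] for this formulation.

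**Theorem 5.1** (Ginzburg). *One has $C_x(1)=CC\bigl(j_{x!}\mathbb C[\,|x|\,]\bigr)$.*

The references treat the Lie algebra version of $\mathrm{St}_x$. The exponential map identifies it with our version in a neighborhood of $\kappa^{-1}(1)$.

**Theorem 5.2.** *For $w\in W^r$ and $\chi\in\mathrm{Op}_\Lambda$, one has*
$$\operatorname{mult}\Bigl(\chi,\bigotimes_aL(w_a\Lambda_a-\rho)\Bigr)=i\Bigl(\chi,\prod_aCC(IC_{w_a})\Bigr).\tag{5.1}$$

**Proof.** Consider one factor. Let $P_{x,w}$ be the Kazhdan–Lusztig polynomials of $W$, which is also the Weyl group of $\check G$. By [KL], [BB] and [BK], the following identities hold in the respective Grothendieck groups:
$$[L_w]=\sum_{x\le w}(-1)^{|w|-|x|}P_{x,w}(1)\,[M_x],$$
$$[IC_w]=\sum_{x\le w}(-1)^{|w|-|x|}P_{x,w}(1)\,\bigl[j_{x!}\mathbb C[\,|x|\,]\bigr].$$
Both sides of (5.1) are additive in each factor. So (5.1) follows from (4.4) and Theorem 5.1. QED

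For $r=1$ this is Theorem 0.4.

**Proof of Corollary 0.5.** The characteristic cycle of the constructible function $(-1)^{|v|}\mathrm{Eu}_v$ is $[T_v]$. By Theorem 5.1,
$$[T_v]=\sum_{u\le v}(-1)^{|v|-|u|}\,\mathrm{Eu}_v(u)\,C_u(1).$$
Now (4.4) gives
$$\Theta_v=\sum_\chi i(\chi,T_v)\,e^{\mu(\chi)}.\tag{5.2}$$
The coefficients are nonnegative. The formula for $\operatorname{ch}L_w$ follows from (0.4). This proves (a).

The coefficient of $e^{v\Lambda-\rho}$ in $\Theta_v$ is $1$. By (5.2), exactly one $\chi$ of that weight has $i(\chi,T_v)>0$. By (0.4) it occurs in $L_v$, so it is $\chi_v$. Applying (0.4) to $L_w$ gives $\operatorname{mult}(\chi_v,L_w)\ge m_{v,w}$. The other inequality in (b) follows from Theorem 2.1(a). QED

**5.2.** For Theorem 0.6 we must move $\phi(\chi)$ to a general point of $T_v$. In this subsection $\Lambda$ is a single regular antidominant integral weight, $v\in W$ is fixed, and $K$ is as in Theorem 0.6. Consider germs at $z=0$ of operators
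$$z\partial+v\Lambda+a(z),\qquad a(z)\in\check{\mathfrak n}.\tag{5.3}$$

For $\alpha>0$ put $k_\alpha=-\langle v\Lambda,\alpha^\vee\rangle$, a nonzero integer. The root vectors $\check e_\alpha$ with $k_\alpha>0$ span
$$\mathfrak u=\check{\mathfrak n}\cap v\check{\mathfrak n}.$$
This is the conormal space to $\mathcal B_v$ at the point $v\check B$.

The equation $(z\partial-k_\alpha)u=f$ has a holomorphic solution whenever $f$ has no term in $z^{k_\alpha}$. By induction on height, a holomorphic $\check N$-valued gauge transformation therefore brings (5.3) to a normal form
$$\nabla_X=z\partial+v\Lambda+\sum_{k_\alpha>0}c_\alpha z^{k_\alpha}\check e_\alpha,\qquad X=\sum_{k_\alpha>0}c_\alpha\check e_\alpha\in\mathfrak u.\tag{5.4}$$
Since $K>k_\alpha$ for all $\alpha$, an operator (5.3) that agrees with $\nabla_X$ modulo $z^K$ is equivalent to $\nabla_X$.

**Lemma 5.3.** *Let $\Omega\subset\mathfrak u$ be Zariski open and dense. If the $K$-jets of $h_1,\dots,h_\ell$ are general, then*
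$$z\partial+v\Lambda+\sum_i h_i(z)\check e_i$$
*is equivalent to some $\nabla_X$ with $X\in\Omega$.*

**Proof.** Put $\mathcal R=\mathbb C[z]/z^K$. The group $\check N(\mathcal R)$ acts on the affine space $\mathcal P$ of operators (5.3) taken modulo $z^K$. Every orbit contains a normal form. So the orbits through the $\nabla_X$ with $X\in\Omega$ form a dense constructible subset of $\mathcal P$. Its interior $\mathcal P^\circ$ is open, dense and invariant.

Let $\mathcal Q\subset\mathcal P$ be the subspace on which $a(z)$ has height one. It suffices to show that $\check N(\mathcal R)\cdot\mathcal Q$ is dense, since $\mathcal Q$ then meets $\mathcal P^\circ$.

Write $\check{\mathfrak n}_k$ for the part of $\check{\mathfrak n}$ of height $k$. At $a=\check e$, the image of the differential of $\check N(\mathcal R)\times\mathcal Q\to\mathcal P$ is
$$\check{\mathfrak n}_1(\mathcal R)+\bigl(z\partial+\operatorname{ad}v\Lambda+\operatorname{ad}\check e\bigr)\,\check{\mathfrak n}(\mathcal R).$$
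The principal $\mathfrak{sl}_2$ gives $[\check e,\check{\mathfrak n}_k]=\check{\mathfrak n}_{k+1}$ for $k\ge1$, as in [K3, §2.5]. The operator $z\partial+\operatorname{ad}v\Lambda$ preserves height. So, modulo this image, any element of height $k+1$ is congruent to one of height $k$. Hence the differential is surjective. QED

**Proof of Theorem 0.6.** Let $z_1=0$, and let the remaining points be the zeros of the $p_i$. Let $\omega_i$ be the fundamental weights. By (4.5), $\chi$ is the Miura transform of
$$\xi=y+\frac{v\Lambda-\rho}{z}+\sum_i\omega_i\frac{p_i'}{p_i}.$$
By Lemma 3.1, $\Psi$ takes values in $\check B$ in the gauge $\partial+\check e+\xi$.

Near $0$ apply the gauge transformation $z^{-\rho}e^{yz}\prod_ip_i^{\omega_i}$ and multiply by $z$. The operator becomes
$$z\partial+v\Lambda+\sum_ih_i\check e_i,\qquad h_i=e^{\langle y,\alpha_i^\vee\rangle z}\,p_i(z).\tag{5.5}$$
It differs from (2.4) by a gauge transformation that is holomorphic at $0$. When the $p_i$ are general, so are the $K$-jets of the $h_i$.

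The set $T_v\setminus\bigcup_{u\ne v}T_u$ is open and dense in $T_v$, and it is stable under $\check B$. It therefore meets the conormal space $\mathfrak u$ in a dense open subset. This subset is stable under scaling, and we call it $\Omega$. By Lemma 5.3, the operator (5.5) is equivalent under $\check N$ to $\nabla_X$ with $X\in\Omega$.

The operator $\nabla_X$ has the fundamental solution $z^{-v\Lambda}z^{-X}$. This solution takes values in $\check B\cap v\check Bv^{-1}$ and has monodromy $\exp(-2\pi iX)$. In this gauge $\Psi$ differs from it by a constant element of $\check B$.

Because $\Lambda$ is regular and integral, the flag that defines $F_1$ has an intrinsic description. It is the horizontal germ whose value at $0$ is the sum of the nonpositive eigenspaces for the adjoint action of the residue. For $\nabla_X$ this germ is the constant $v\check B$.

Consequently $(g_1,F_1)$ is $\check B$-conjugate to $(\exp(-2\pi iX),v\check B)$. It lies on $T_v$ and on no other $T_u$.

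At each auxiliary point the module is finite-dimensional, so its cycle is the zero section $T_{w_0}$. Theorem 5.2 now gives
$$\operatorname{mult}(\chi,L_w\otimes V)=m_{v,w}\cdot i\bigl(\chi,\,T_v\times T_{w_0}\times\dots\times T_{w_0}\bigr)$$
for every $w$. Take $w=v$. The left side is then $1$, because the highest weight space of $L_v\otimes V$ is a line. Since $m_{v,v}=1$, the intersection multiplicity equals $1$. This proves (0.5). QED
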